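# Convex bodies with almost the same shadows

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is proved that if $K$ and $L$ are symmetric convex bodies in $\mathbb R^n$ whose 1-codimensional shadows have the same volumes up to a factor $1+\varepsilon\le 2$, then

$$K\subset (1+C_n\varepsilon^{1/n})L .$$

The exponent cannot be raised beyond $1/(n-1)$. This confirms a conjecture of Bourgain and Lindenstrauss; the earlier exponents were of order $1/n^2$. For $k$-dimensional shadows the exponent is $1/(k+1)$ and the constant does not depend on $n$.

A.M.S. Subject Classification: 52A20, 52A39, 52A40

## §0. Introduction.

This paper asks how closely a convex body is determined by approximate knowledge of the volumes of its shadows. All bodies will be symmetric about the origin. The orthogonal projection of $K$ onto a subspace $E$ is written $P_EK$, and for a unit vector $u$ the projection onto $u^\perp$ is written $P_uK$. Volume in the appropriate dimension is $|\cdot|$. The support function, norm and surface area measure of $K$ are $h_K$, $\|\cdot\|_K$ and $S_K$, and $\sigma$ is the uniform probability on $S^{n-1}$.

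Shadows depend linearly on the surface area measure:

$$|P_uK|=\frac12\int_{S^{n-1}}|\langle u,v\rangle|\,dS_K(v).\tag{1}$$

The right side is a norm in $u$, with unit ball $\Pi^*(K)$. Petty [P] showed that for every invertible linear map $T$,

$$\Pi^*(TK)=|\det T|^{-1}\,T\,\Pi^*(K).\tag{2}$$

Ball's paper [Ba] examines what the shadows reveal about the volume of a body. It shows, for example, that a body may have larger shadows than a Euclidean ball in every direction and yet have a volume which is smaller by a factor of order $\sqrt n$. Behind such comparisons lies Aleksandrov's theorem [A] that the exact volumes of the shadows reveal everything: $\Pi^*$ is injective on symmetric bodies.

The transform (1) is strongly smoothing, so any continuity of its inverse has to come from convexity. Bourgain and Lindenstrauss [B-L] proved that the inverse of $\Pi^*$ is Hölder continuous. In terms of the Banach–Mazur distance $d$,

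$$d(K,L)-1\le C_n\big(d(\Pi^*(K),\Pi^*(L))-1\big)^{1/a}\tag{3}$$

with $a=n(n+5)/2$. They conjectured that $a$ can be taken proportional to $n$. The exponent was improved by Campi [C] for $n=3$ and by Kiderlen [Ki] in general, but remained of order $n^2$; see also [H-S]. Böröczky [Bö] describes the conjecture as wide open, and I know of no later progress on the order of $a$.

The first section shows that (3) holds with $a=n$, and that it fails for every $a<n-1$. The earlier proofs have two stages. Spherical harmonics are used to compare mixed volumes, and a stability theorem for Minkowski's inequality is then used to compare the bodies. Each stage costs a factor of order $n$ in the exponent. The argument here confines both stages to the set of directions in which $K$ sticks furthest out of $L$. If this set carries little surface area, the second loss is large but the first is correspondingly small, and the two never multiply.

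The second section contains the approximation theorem that makes this possible. It replaces spherical harmonics by a decomposition adapted to the shape of the bodies.

The paper does not decide where the best exponent lies between $n-1$ and $n$. Nor does it bear on Vaaler's conjecture about sections, which is the other theme of [Ba].

## §1. A stable form of Aleksandrov's theorem.

Aleksandrov's theorem holds for shadows of every dimension, and so does the principal result. (The case $k=1$ is trivial.)

**Theorem 1.** *For each $k\ge2$ there is a constant $C_k$ with the following property. Let $n>k$ and $0<\varepsilon\le1$, and let $K$ and $L$ be symmetric convex bodies in $\mathbb R^n$ such that*

$$(1+\varepsilon)^{-1}|P_EK|\le |P_EL|\le(1+\varepsilon)|P_EK|$$

*for every $k$-dimensional subspace $E$. Then*

$$K\subset\big(1+C_k\varepsilon^{1/(k+1)}\big)L .$$

**Corollary 2.** *For $n\ge3$, inequality (3) holds with $a=n$ for all symmetric convex bodies in $\mathbb R^n$.*

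The exponents are nearly the best possible. Let $Q=[-1,1]^n$ and, for $0<\delta\le1$, let

$$L=\Big\{x\in Q:\ \Big|\sum x_i\Big|\le n-\delta\Big\}.$$

The set $Q\setminus L$ consists of two simplices of diameter $\sqrt2\,\delta$, so the $k$-dimensional shadows of $Q$ and $L$ agree up to a factor $1+O(\delta^k)$. But $Q\not\subset(1+\delta/n)L$. Hence the exponent in Theorem 1 cannot exceed $1/k$.

Moreover $d(Q,L)\ge1+\delta/2n$, which rules out $a<n-1$ in (3). Indeed, suppose that $L\subset Z\subset(1+\eta)L$ for a symmetric parallelotope $Z$. The vertices of $Q$ other than $-(1,\dots,1)$ form a set of diameter at most 2 in $\|\cdot\|_L$, and hence in $\|\cdot\|_Z$. So they lie in a translate $z+Z\subset z+(1+\eta)L$. This forces $|z_i|\le\eta$ for each $i$, and the vertex $(1,\dots,1)$ then gives $n-n\eta\le(1+\eta)(n-\delta)$.

Theorem 1 will be obtained from a normalised statement, which also allows the error in the shadows to be measured on average. Call a symmetric convex body *$R$-round* if it lies between $R^{-1}B_2^n$ and $RB_2^n$. For the rest of the paper

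$$n\ge3,\qquad 1\le p\le\infty,\qquad q=n+\frac{2(n-1)}p .$$

**Theorem 3.** *Let $K$ and $L$ be $R$-round bodies in $\mathbb R^n$, and suppose that the function $u\mapsto|P_uK|-|P_uL|$ has norm at most $\varepsilon>0$ in $L_p(\sigma)$. Then*

$$K\subset(1+C\varepsilon^{1/q})L,$$

*where $C$ depends only on $n$ and $R$.*

The normalisation is supplied by a familiar consequence of John's theorem.

**Lemma 4.** *Suppose that all 1-codimensional shadows of a symmetric convex body $W\subset\mathbb R^n$ have volume between $r^{n-1}$ and $\gamma r^{n-1}$. Then $r^{-1}W$ is $R$-round for some $R$ depending only on $n$ and $\gamma$.*

**Proof.** Take $r=1$. There is an ellipsoid $\mathcal E$ with $\mathcal E\subset W\subset\sqrt n\,\mathcal E$. If its semi-axes are $a_1,\dots,a_n$, the shadows along the axes show that each product $\prod_{j\ne i}a_j$ is bounded above and below. Hence so is each $a_i$. $\square$

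**Proof of Theorem 1 and Corollary 2.** Any unit vector $u$ lies in a subspace $F$ of dimension $k+1$, and $h_K(u)$ is the support function of $P_FK$ at $u$. The bodies $P_FK$ and $P_FL$ inherit the hypothesis. So it may be assumed that $n=k+1$.

By (2), the hypothesis is unaffected if the same linear map is applied to both bodies, so $K$ may be taken to be $\sqrt n$-round. By Lemma 4 both bodies are then $R$-round for some $R=R(n)$, and their shadows differ by at most a multiple of $\varepsilon$. Theorem 3 with $p=\infty$ gives the result.

For the corollary, let $d(\Pi^*(K),\Pi^*(L))=1+\varepsilon$. By (2), every linear image of $\Pi^*(L)$ has the form $\Pi^*(TL)$. So the shadows of $K$ and of some $TL$ agree up to a factor $1+\varepsilon$. If $\varepsilon\le1$, apply Theorem 1 in both directions. If $\varepsilon>1$, use the bound $d(K,L)\le n$. $\square$

From now on $c$ and $C$ denote positive constants which depend only on $n$ and $R$ and may change from line to line.

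The proof of Theorem 3 uses the standard facts about mixed volumes, for which see [S]. One has $\int h_A\,dS_A=n|A|$, and Minkowski's inequality states that

$$\int h_A\,dS_B\ge n|B|^{\frac{n-1}n}|A|^{\frac1n}.\tag{4}$$

Minkowski's existence theorem states that every even, finitely supported measure on the sphere whose support spans $\mathbb R^n$ is the surface area measure of a symmetric polytope. Inequality (4) has the following consequence, which plays the part of a maximum principle.

**Lemma 5.** *Let $A$ and $B$ be symmetric convex bodies with $A\subset\lambda B$, where $\lambda\ge1$. Put $H=\operatorname{conv}(A\cup B)$ and $g=(h_A-h_B)_+$. Then*

$$\int g\,dS_A\le\lambda^{n-1}\int g\,dS_B\qquad\text{and}\qquad |H\setminus B|\le\lambda^{n-1}\int g\,dS_B .$$

**Proof.** Let $\gamma=n(|H|^{1/n}-|B|^{1/n})$. Since $g=h_H-h_B$, two applications of (4) give

$$\int g\,dS_B\ge\gamma|B|^{\frac{n-1}n},\qquad \int g\,dS_H\le\gamma|H|^{\frac{n-1}n}.$$

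Also $|H|-|B|\le\gamma|H|^{(n-1)/n}$ and $|H|\le\lambda^n|B|$. Finally, $A$ and $H$ have the same face in every direction where $g>0$, so $S_A=S_H$ on that set. $\square$

The next lemma is the sharp stability theorem of Figalli, Maggi and Pratelli [F-M-P, Theorem 1.1], specialised to symmetric convex bodies.

**Lemma 6.** *There is a $c_n>0$ such that if $K$ and $L$ are symmetric convex bodies and $|aK|=|L|$, then*

$$\int h_K\,dS_L\ge n|L|^{\frac{n-1}n}|K|^{\frac1n}\Big(1+c_n\frac{|L\,\triangle\,aK|^2}{|L|^2}\Big).\qquad\square$$

In [F-M-P] the symmetric difference is minimised over translates of $aK$. Here the minimum occurs at the origin, because $x\mapsto|L\cap(x+aK)|$ is even and log-concave.

The information about shadows enters only through the following lemma, which is proved in Section 2. Its essential feature is that both error terms are small when $A$ comes close to the boundary of $B$ on only a small set.

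**Lemma 7.** *There are constants $\kappa\ge1$ and $C$, depending only on $n$ and $R$, for which the following holds. Let $A$ and $B$ be $R$-round, with $A\subset(1+s)B$ for some $0<s\le1$. Put*

$$g=(h_A-h_B)_+,\qquad \Omega=\{u\in S^{n-1}:h_A(u)\ge(1-\kappa s)h_B(u)\},$$

$$M=\frac1s\int\big(h_A-(1-2\kappa s)h_B\big)_+\,dS_B .$$

*Let $\nu$ be a finite even signed measure on $S^{n-1}$ such that $\Delta(u)=\int|\langle u,v\rangle|\,d\nu(v)$ has norm at most $\varepsilon$ in $L_p(\sigma)$. Then for every $0<\eta\le s$,*

$$\Big|\int g\,d\nu\Big|\le C\eta\,|\nu|(\Omega)+C\varepsilon\,M^{1/2}\eta^{1-q/2}.$$

It will be applied to $\nu=S_L-S_K$. By (1), this measure satisfies the hypothesis with $2\varepsilon$ in place of $\varepsilon$. A first application shows that $K$ and $L$ are close on average.

**Lemma 8.** *Under the hypotheses of Theorem 3, with $\varepsilon\le1$,*

$$\int(h_K-h_L)_+\,dS_L\le C\varepsilon^{1/q}.$$

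**Proof.** Put $\tau=\varepsilon^{2/q}$. Apply Lemma 7 with $A=2K$, $B=K$, $s=1$ and $\eta=\tau$, and then with $L$ in place of $K$. This gives

$$\Big|\int h_K\,dS_L-n|K|\Big|\le C\tau,\qquad\Big|\int h_L\,dS_K-n|L|\Big|\le C\tau .$$

By (4), the volumes of $K$ and $L$ differ by at most $C\tau$. Lemma 6 now shows that $|K\triangle L|\le C\sqrt\tau$. Moreover $\int(h_K-h_L)\,dS_L\le C\tau$, so it remains to estimate the integral of $(h_L-h_K)_+$.

If $x\in\partial L$ has outer normal $u$, then $h_L(u)=\langle x,u\rangle\le\|x\|_Kh_K(u)$. Hence

$$\int(h_L-h_K)_+\,dS_L\le\int_{\partial L}\big(1-\|x\|_K^{-n}\big)_+\langle x,u\rangle\,dx=n|L\setminus K|\le C\sqrt\tau .\qquad\square$$

The proof of Theorem 3 upgrades this average estimate to a uniform one. It examines the level sets of $h_K/h_L$, in the spirit of De Giorgi's method, and uses a barrier obtained by solving a Minkowski problem on one of them. Auxiliary equations of this kind are used for the complex Monge–Ampère equation by Guo, Phong and Tong [G-P-T].

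**Proof of Theorem 3.** We may assume that $\varepsilon\le1$. We may also assume that $K$ is a polytope, by replacing it with a symmetric polytope between $K$ and $(1+\varepsilon)K$; this changes $\varepsilon$ and $R$ by bounded factors. Let $\kappa$ be the constant of Lemma 7 for $3R$-round bodies.

Let $1+\delta$ be the least number with $K\subset(1+\delta)L$, so that $1+\delta\le R^2$. Suppose that

$$\delta>T\varepsilon^{1/q}.$$

It will be shown that this is impossible if $T$ is large enough in terms of $n$ and $R$. In particular $\varepsilon\le1$ still holds after the replacement of $K$. None of the constants below depends on $T$.

For $0<t\le\delta$ put

$$\lambda(t)=1+\delta-t,\qquad I(t)=\int\big(h_K-\lambda(t)h_L\big)_+\,dS_L .$$

The function $I$ is increasing, and by Lemma 8

$$I(\delta)\le C\delta/T.\tag{5}$$

Choose $x\in K$ with $\|x\|_L=1+\delta$. If $\tau=t/(3+\delta)$, the set $(1-\tau)x+\tau L$ lies in the convex hull of $K$ and $\lambda(t)L$, and is disjoint from $\lambda(t)L$. The second inequality of Lemma 5 therefore gives

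$$I(t)\ge ct^n.\tag{6}$$

Together, (5) and (6) show that $\delta\le1$ when $T$ is large.

If $0<t<t'\le\delta$, then $h_K-\lambda(t')h_L\ge c(t'-t)$ wherever $h_K\ge\lambda(t)h_L$. So the first inequality of Lemma 5 gives

$$(S_K+S_L)\{h_K\ge\lambda(t)h_L\}\le\frac{C\,I(t')}{t'-t}.\tag{7}$$

*The choice of a level.* Let $N=2+8\kappa$ and $\beta=2n(n-1)+1$. Since $\beta>n$, (6) shows that there is a first $j\ge1$ for which

$$I(\delta N^{-j})\ge N^{-\beta}I(\delta N^{-j+1}).$$

Fix $t=\delta N^{-j}$, and put

$$m=I(t)/t,\qquad r=m^{1/(n-1)}.$$

Then

$$I(Nt)\le Cmt.\tag{8}$$

The minimality of $j$ gives $I(t)\le I(Nt)\le N^\beta(t/\delta)^\beta I(\delta)$. Combined with (5) and (6), this yields

$$ct\le r\le CT^{-1/(n-1)}(t/\delta)^{2n}.\tag{9}$$

*The barrier.* Let $\Omega_0=\{u: h_K(u)>\lambda(2t)h_L(u)\}$. By (7) and (8), $S_K(\Omega_0)\le Cm$. Let $W$ be the symmetric polytope whose surface area measure is the restriction of $S_K$ to $\Omega_0$, plus a mass $m$ at each of the points $\pm e_1,\dots,\pm e_n$. By (1), the shadows of $W$ have volumes between $m$ and $Cm$. So $W\subset CrL$ by Lemma 4.

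Put $\alpha=c_1t/r$, where the constant $c_1$ is small enough that

$$\alpha\le1\qquad\text{and}\qquad\alpha W\subset tL .$$

By (9), $\alpha\ge cT^{1/(n-1)}\delta$. Hence $\alpha\ge4\delta$ when $T$ is large. Now set

$$A=K+\alpha W,\qquad B=\lambda(t)L,\qquad s=2t,\qquad g=(h_A-h_B)_+ .$$

These bodies are $3R$-round, and $A\subset(1+s)B$. Since $h_K\le h_A\le h_K+th_L$, the function $g$ vanishes outside $\Omega_0$, and $\int g\,dS_L\ge I(t)=mt$.

Consider a facet of $K$ whose normal lies in $\Omega_0$. The corresponding facet of $W$ has at least the same area. By the Brunn–Minkowski inequality, the corresponding facet of $A$ is at least $(1+\alpha)^{n-1}$ times as large. Hence, by Lemma 5,

$$(1+\alpha)^{n-1}\int g\,dS_K\le\int g\,dS_A\le\big((1+s)\lambda(t)\big)^{n-1}\int g\,dS_L .$$

Here $(1+s)\lambda(t)\le1+2\delta\le1+\alpha/2$. It follows that $\int g\,dS_K\le(1-\alpha/4)\int g\,dS_L$. So, with $\nu=S_L-S_K$,

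$$\int g\,d\nu\ge\frac{\alpha mt}4.\tag{10}$$

*The contradiction.* Let $\Omega$ and $M$ be as in Lemma 7. Using $h_A\le h_K+th_L$ and $\lambda(t)\le2$, we get

$$\Omega\subset\{h_K\ge\lambda((2+4\kappa)t)\,h_L\},\qquad h_A-(1-2\kappa s)h_B\le h_K-\lambda(Nt)h_L .$$

So $|\nu|(\Omega)\le Cm$ and $M\le Cm$, by (7) and (8). Lemma 7 and (10) give a constant $C_2\ge1$ such that, for $0<\eta\le s$,

$$\frac{\alpha mt}4\le C_2\,\eta m+C\varepsilon\,m^{1/2}\eta^{1-q/2}.$$

Take $\eta=\alpha t/8C_2$, which is a constant multiple of $t^2/r$. Then

$$\varepsilon\ge c\,m^{1/2}\eta^{q/2}\ge c\,t^q\,r^{-(q-n+1)/2}.\tag{11}$$

When $T$ is large, (9) gives $r\le(t/\delta)^{2n}$. Since $n(q-n+1)\ge q$, it follows from (11) that

$$\varepsilon\ge c\,\delta^q>cT^q\varepsilon .$$

This is false for large $T$. $\square$

**Remark 1.** The shadow volumes of $R$-round bodies are Lipschitz functions of the direction. So if two such bodies have equal shadows in the directions of an $\eta$-net of the sphere, their Hausdorff distance is at most $C\eta^{1/n}$.

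**Remark 2.** For $p=\infty$, (11) reads $\varepsilon\ge ct^nr^{-1/2}$. The full exponent $n$ is thus called for only when the bodies differ across a substantial part of their boundaries. The truncated cube is at the other extreme, with $r$ comparable to $t$. I know of no example which needs an exponent larger than $n-1$.

## §2. Approximation by differences of zonoids.

This section contains the proof of Lemma 7. The function $g$ will be approximated to within $C\eta$, without much enlarging its support, by a superposition of the functions $|\langle x,\cdot\rangle|$. The integrals of these functions against $\nu$ are controlled by hypothesis.

The approximation is built from ellipsoids on which the relevant support functions are nearly linear. They play the role of the cap coverings of Bárány and Larman [Bá-L], and are counted by a pairing of primal and dual volumes similar to that of Arya, da Fonseca and Mount [A-F-M]. It is convenient to take them from the logarithmic Laplace transform, whose use in convexity goes back to Klartag [Kl]. The local properties needed are essentially those established by Bubeck and Eldan [B-E]; short proofs are included.

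Let $H=\operatorname{conv}(A\cup B)$, so that $g=h_H-h_B$, and let

$$D=A+B+H .$$

Support functions are regarded as homogeneous functions on $\mathbb R^n$. For $\xi\in\mathbb R^n$, let $\mu_\xi$ be the probability on $D$ with density proportional to $e^{\langle\xi,x\rangle}$. Let $b(\xi)\in D$ be its barycentre and $\Sigma(\xi)$ its covariance matrix. These are the gradient and Hessian of the strictly convex function $\log\int_De^{\langle\xi,x\rangle}dx$. In particular $b$ is injective, with derivative $\Sigma$. Write

$$\|z\|_\xi=\langle\Sigma(\xi)z,z\rangle^{1/2},\qquad Q(\xi,\rho)=\{\zeta:\|\zeta-\xi\|_\xi\le\rho\}.$$

**Lemma 9.** *There is an absolute constant $0<\rho_0\le1$ such that, for every $\xi$:*

*(a) $\langle b(\xi),\xi\rangle\ge h_D(\xi)-n$ and $\|\xi\|_\xi\le n+1$;*

*(b) if $\zeta\in Q(\xi,\rho_0)$, the norms $\|\cdot\|_\xi$ and $\|\cdot\|_\zeta$ agree up to a factor 2;*

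*(c) each of $h_A$, $h_B$ and $h_H$ is within $C$ of a linear function on $Q(\xi,\rho_0)$;*

*(d) $|z|\le C(1+|\xi|)\|z\|_\xi$ for all $z$.*

**Proof.** (a) Choose $x_0\in D$ with $\langle x_0,\xi\rangle=h_D(\xi)$, and put $Y(x)=\langle x_0-x,\xi\rangle$, which is non-negative on $D$. For $i=0,1$, the vector field $Y^ie^{-Y}(x-x_0)$ has non-negative flux out of $D$. Its divergence is $(n+i-Y)Y^ie^{-Y}$. Hence $\int Y\,d\mu_\xi\le n$ and $\int Y^2d\mu_\xi\le n(n+1)$.

(b) The derivative of $\|w\|^2_{\xi+\tau z}$ with respect to $\tau$ is a third central moment of $\mu_{\xi+\tau z}$. For log-concave probabilities, the $L_4$ and $L_2$ norms of affine functions are equivalent, by Borell's lemma [M-S, Appendix III]. So there is an absolute constant $C_0\ge1$ with

$$\Big|\frac d{d\tau}\log\|w\|_{\xi+\tau z}\Big|\le C_0\|z\|_{\xi+\tau z}.$$

Let $\rho_0=1/4C_0$ and suppose that $0<\|z\|_\xi\le\rho_0$. The case $w=z$ shows that $\|z\|_{\xi+\tau z}^{-1}$ is $C_0$-Lipschitz in $\tau$. Hence $\|z\|_{\xi+\tau z}\le1/3C_0$ for $0\le\tau\le1$. So $\log\|w\|_{\xi+\tau z}$ changes by at most $1/3$ on this interval.

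(c) Let $\zeta=\xi+z\in Q(\xi,\rho_0)$. By (a) and (b),

$$h_D(\zeta)-\langle b(\xi),\zeta\rangle\le n+\int_0^1\langle\Sigma(\xi+\tau z)z,\zeta\rangle\,d\tau\le n+4\|z\|_\xi\|\zeta\|_\xi\le C.\tag{12}$$

Write $b(\xi)=x_A+x_B+x_H$ with summands in $A$, $B$ and $H$. The left side of (12) is the sum of $h_A(\zeta)-\langle x_A,\zeta\rangle$ and two similar terms. All three are non-negative, so each is at most $C$.

(d) If $\|z\|_\xi=\rho_0$, the symmetry of $D$ and (12) give

$$2h_D(z)\le h_D(\xi+z)+h_D(\xi-z)\le2h_D(\xi)+C .$$

Since $D$ is $3R$-round, (d) follows by homogeneity. $\square$

By (d), a constant $0<\rho\le\rho_0/27$ can be fixed so small that

$$|\zeta-\zeta'|\le\tfrac14(1+|\zeta|)\qquad\text{whenever }\zeta,\zeta'\in Q(\xi,27\rho).\tag{13}$$

The next lemma is the usual partition of unity for a slowly varying metric [H, §1.4]. A function will be called *tame* on $Q(\xi,\rho)$ if its derivatives of every order $l\ge0$, measured in $\|\cdot\|_\xi$, are bounded there by constants depending only on $l$, $n$ and $R$.

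**Lemma 10.** *There is a locally finite covering of $\mathbb R^n$ by ellipsoids $Q_i=Q(\xi_i,\rho)$, and a smooth partition of unity $(\varphi_i)$ with $\varphi_i$ supported in $Q_i$, with the following properties. Each $Q_i$ meets at most $C$ others. If $Q_j$ meets $Q_i$, then $Q_j$ is contained in $Q_i^*=Q(\xi_i,9\rho)$ and $\varphi_i$ is tame on $Q_j$.*

**Proof.** Choose a maximal family of disjoint ellipsoids $Q(\xi_i,\rho/20)$. By Lemma 9(b), if two ellipsoids of radius at most $\rho$ meet, the norms at their centres agree up to a factor 4. It follows that the ellipsoids $Q(\xi_i,\rho/4)$ cover $\mathbb R^n$, and that $Q_j\subset Q_i^*$ whenever $Q_j$ meets $Q_i$. A comparison of volumes bounds the number of such $j$ and gives local finiteness.

Fix a smooth function $\psi\ge0$, supported in $(-1,1)$ and equal to 1 on $[0,1/4]$. Put $\psi_i(\xi)=\psi(\rho^{-2}\|\xi-\xi_i\|_{\xi_i}^2)$ and $\varphi_i=\psi_i/\sum_l\psi_l$. $\square$

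**Proof of Lemma 7.** Call an index $i$ *active* if $g$ does not vanish identically on $Q_i^*$. For active $i$, Lemma 9(c) provides a linear function $a_i$ with $|g-a_i|\le C$ on $Q_i^*$. For the other indices put $a_i=0$. Define

$$G=\sum_i\varphi_ia_i,\qquad\Psi(\xi)=\langle\xi,\nabla G(\xi)\rangle-G(\xi).$$

Then $|G-g|\le C$ everywhere, and $g$, $G$ and $\Psi$ all vanish outside the union of the active $Q_i$.

If $Q_i$ meets $Q_j$, the linear function $a_i-a_j$ is bounded by $C$ on $Q_j$, and so is tame there. Hence $G-a_j$ is tame on $Q_j$. Subtracting a linear function from $G$ does not alter $\Psi$, and $\|\xi\|_{\xi_j}\le n+2$ on $Q_j$. Therefore $\Psi$ is tame on every $Q_j$.

If $Q_j$ meets the ball $\{|\xi|\le2/s\}$, then $0\le g\le sh_B\le C$ on $Q_j$, by (13). On these ellipsoids $a_j$ is tame, and hence so is $G$ itself.

*The location of the active ellipsoids.* Let $U$ be the set of points $\xi$ with $|\xi|\ge1/2s$ which belong to some active $Q_i^*$. Put $f=h_A-h_B$, so that $f\le sh_B$ everywhere and

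$$h_D=3h_B+f+f_+ .$$

Let $\xi\in U$ lie in the active ellipsoid $Q_i^*$, and choose $\zeta\in Q_i^*$ with $f(\zeta)>0$. The point $\zeta'=2\zeta-\xi$ lies in $Q(\xi_i,27\rho)$, where $f$ is within $C$ of a linear function. So, using (13),

$$f(\xi)\ge2f(\zeta)-f(\zeta')-C\ge-Cs|\xi| .$$

By Lemma 9(a), $\langle b(\xi),\xi\rangle\ge3h_B(\xi)+f(\xi)-n$, and $n\le Cs|\xi|$. Hence there is a constant $\kappa_1\ge1$ such that

$$f(\xi)\ge-\kappa_1s\,h_B(\xi)\quad\text{and}\quad\langle b(\xi),\xi\rangle>3(1-\kappa_1s)h_B(\xi)\qquad(\xi\in U).\tag{14}$$

Take $\kappa=6\kappa_1$. The first inequality shows that the direction of every point of $U$ lies in $\Omega$.

Let $\Gamma\subset S^{n-1}$ be the set of directions of the points of $b(U)$. We claim that

$$\sigma(\Gamma)\le CM.\tag{15}$$

If $2\kappa s\ge1$, then $M\ge c$ and there is nothing to prove. Otherwise $\kappa_1s<1/12$; put $B'=3(1-2\kappa_1s)B$, so that $D\subset3B'$. By (14), every ray with direction in $\Gamma$ contains a point of $D$ outside $3(1-\kappa_1s)B$. So it meets $D\setminus B'$ in a segment of length at least $cs$. Polar coordinates and Lemma 5 give

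$$s\,\sigma(\Gamma)\le C|D\setminus B'|\le C\int(h_D-h_{B'})_+\,dS_{B'} .$$

Since $h_D-h_{B'}=f+f_++\kappa sh_B\le2(f+2\kappa sh_B)_+$, this proves (15).

Now let $U_t=\{\xi\in U:t\le|\xi|\le2t\}$. By Lemma 9(a), the points of $b(U_t)$ satisfy $1-C/t\le\|x\|_D\le1$. So (15) gives

$$\int_{U_t}\det\Sigma=|b(U_t)|\le\frac{CM}t .$$

Since $b$ is bounded, the divergence theorem gives

$$\int_{U_t}\operatorname{tr}\Sigma\le\int_{|\xi|\le2t}\operatorname{div}b\le Ct^{n-1}.$$

Apply the Cauchy–Schwarz inequality on each $U_t$ and sum over dyadic $t$. Because $n\ge3$, the sum is dominated by its last term, and

$$\int_{U\cap\{|\xi|\le3/\eta\}}(\operatorname{tr}\Sigma\cdot\det\Sigma)^{1/2}\,d\xi\le CM^{1/2}\eta^{-(n-2)/2}.\tag{16}$$

*The approximation.* Fix a smooth non-increasing function $\chi$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. For $u\in S^{n-1}$ define

$$\widetilde g(u)=-\int_0^\infty\eta\,\chi'(\eta t)\,\frac{G(tu)}t\,dt .$$

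This is an average of $G(tu)/t$ over $1/\eta\le t\le2/\eta$. Hence $|\widetilde g-g|\le C\eta$. Since $1/\eta\ge1/s$, both functions vanish outside $\Omega$. Therefore

$$\Big|\int(g-\widetilde g)\,d\nu\Big|\le C\eta\,|\nu|(\Omega).\tag{17}$$

The derivative of $G(tu)/t$ is $\Psi(tu)/t^2$. An integration by parts gives

$$\widetilde g(u)=\int_0^\infty\Phi(tu)\,\frac{dt}{t^2},$$

where

$$\Phi(\xi)=\big(\chi(\eta|\xi|)-\chi(s|\xi|)\big)\Psi(\xi)-s|\xi|\,\chi'(s|\xi|)\,G(\xi).$$

The function $\Phi$ is smooth and is supported in $\{1/s\le|\xi|\le2/\eta\}$. The radial factors are tame on every $Q_j$, by Lemma 9(d) and (13). The term containing $G$ is present only where $|\xi|\le2/s$. So $\Phi$ is tame on every $Q_j$.

*The estimate for $\widetilde g$.* The remaining step uses the Fourier representation of a function by ridge functions, as in Barron [Bar]. Write $\Phi(\xi)=\int\widehat\Phi(x)e^{i\langle x,\xi\rangle}dx$. Since $\Phi(0)=0$, the even part of $\Phi$ is

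$$\int\widehat\Phi(x)\big(\cos\langle x,\xi\rangle-1\big)\,dx .$$

Now $\int_0^\infty(1-\cos at)\,t^{-2}dt=\frac\pi2|a|$, and $\nu$ is even. Hence

$$\int\widetilde g\,d\nu=-\frac\pi2\int\widehat\Phi(x)\,|x|\,\Delta(x/|x|)\,dx.\tag{18}$$

Split $\Phi$ into the pieces $\Phi_j=\varphi_j\Phi$, and let $J$ be the finite set of $j$ with $\Phi_j\ne0$. If $j\in J$, then $Q_j$ meets both an active $Q_i$ and the support of $\Phi$. So, by Lemma 10 and (13),

$$Q_j\subset U\cap\{|\xi|\le3/\eta\}.$$

Put $\Sigma_j=\Sigma(\xi_j)$ and $\ell_j=(\operatorname{tr}\Sigma_j)^{1/2}$. Then $\ell_j\le C$, and by Lemma 9(d) all eigenvalues of $\Sigma_j^{1/2}$ are at least $c\eta$.

After the substitution $\xi=\xi_j+\Sigma_j^{-1/2}y$, the function $\Phi_j$ is supported in the unit ball and has bounded derivatives of each order. Consequently

$$|\widehat{\Phi}_j(x)|\le C(\det\Sigma_j)^{-1/2}\big(1+|\Sigma_j^{-1/2}x|\big)^{-n-2}.$$

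So the function $w_j(u)=\int_0^\infty t^n|\widehat\Phi_j(tu)|\,dt$ on the sphere satisfies

$$\|w_j\|_{L_1(\sigma)}\le C\ell_j,\qquad\|w_j\|_\infty\le C\ell_j^{\,n+1}(\det\Sigma_j)^{-1/2}\le C\ell_j\,\eta^{-(n-1)} .$$

By Hölder's inequality, the contribution of $\Phi_j$ to (18) is at most $C\varepsilon\,\ell_j\,\eta^{-(n-1)/p}$ in absolute value.

Finally, $Q_j$ has volume comparable to $(\det\Sigma_j)^{-1/2}$, and $\Sigma$ is comparable to $\Sigma_j$ throughout $Q_j$. The $Q_j$ have bounded overlap, so (16) gives

$$\sum_{j\in J}\ell_j\le C\sum_{j\in J}\int_{Q_j}(\operatorname{tr}\Sigma\cdot\det\Sigma)^{1/2}\,d\xi\le CM^{1/2}\eta^{-(n-2)/2}.$$

Since $(n-2)/2+(n-1)/p=q/2-1$, it follows that

$$\Big|\int\widetilde g\,d\nu\Big|\le C\varepsilon\,M^{1/2}\eta^{1-q/2}.$$

Together with (17), this proves the lemma. $\square$

**Remark.** With $A=2B$ and $p=\infty$, Lemma 7 shows that two $R$-round bodies whose shadows differ by at most $\varepsilon\le1$ have mixed volumes $\frac1n\int h_B\,dS_K$ and $\frac1n\int h_B\,dS_L$ within $C\varepsilon^{2/n}$ of each other, for every $R$-round $B$. Used on its own, in the manner of the earlier proofs, this estimate would still lead to an exponent of order $n^2$ in (3). The improvement comes from the factors $|\nu|(\Omega)$ and $M^{1/2}$.
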